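\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\m{\mathfrak{m}}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\wt{\widetilde}

\begin{document}

\title{The Riemannian Penrose inequality with Newtonian binding energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an additive form of the Riemannian Penrose inequality in dimension three. The ADM mass is at least the sum of the masses of the black holes, minus their Newtonian binding energy $\sum_{i<j}m_im_j/d_{ij}$, minus an error of higher order. The distances $d_{ij}$ are defined by inverse mean curvature flow, and the coefficient of the binding energy is sharp. We also prove additive lower bounds, with constants independent of the number of components, for horizons, for Hawking masses of outer-minimizing spheres, and for the total scalar curvature.
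\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(M,g)$ be an asymptotically flat $3$-manifold of nonnegative scalar curvature, bounded by an outermost minimal surface with components $\Sigma_1,\dots,\Sigma_N$. The mass of the $i$-th black hole is
\[
m_i=\sqrt{|\Sigma_i|/16\pi}.
\]
Huisken and Ilmanen \cite{HI} proved that the ADM mass satisfies $\m\ge\max_i m_i$, and Bray \cite{Bray} proved that
\begin{equation}\label{e-Bray}
\m\ge\big(m_1^2+\dots+m_N^2\big)^{1/2}.
\end{equation}
For connected boundary there is now a proof by $p$-harmonic functions \cite{AMMO}. Hirsch, Miao and Tam \cite{HMT} used such functions to recover the bound of \cite{HI} on the Hawking mass of a connected outer-minimizing boundary. Inequality \eqref{e-Bray} has been extended to higher dimensions \cite{BrayLee,BiZhu}, and a proof for general initial data is given in the preprint \cite{OAI}.

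These inequalities depend only on the total area of the horizon. For $N$ equal black holes they give $\sqrt N\,m_1$, however far apart the holes are. Newtonian gravity predicts instead
\begin{equation}\label{e-Newton}
\sum_i m_i-\sum_{i<j}\frac{m_im_j}{d_{ij}},
\end{equation}
where $d_{ij}$ are the mutual distances. Brill and Lindquist \cite{BL} found this value, to leading orders, for their explicit conformally flat data. Gibbons \cite{Gibbons} proposed a purely additive Penrose inequality, in a form that allows charge; the binding energy makes it false \cite{DWY}. See \cite{Mars} for a survey. It is natural to ask whether \eqref{e-Newton} bounds the mass from below for \emph{all} metrics of nonnegative scalar curvature. We show that it does, up to an error of higher order.

Throughout, manifolds are connected, orientable and complete, with compact boundary. \emph{Asymptotically flat} (AF) means that there is one end, on which $g_{ij}-\delta_{ij}\in C^{2,\alpha}_{-\sigma}$ for some $\sigma>\frac12$, and that the scalar curvature $R$ is integrable. An \emph{exterior region} is an AF $3$-manifold whose boundary is minimal and which contains no other compact minimal surface. It is diffeomorphic to $\R^3$ minus finitely many balls \cite[Lemma 4.1]{HI}.

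We measure distance by area, since the Riemannian distance also records the length of the throats around the horizons. Huisken and Ilmanen constructed a weak inverse mean curvature flow in $M$ that starts at $\Sigma_i$ and jumps over the other horizons; it is recalled in Section \ref{s-flow}. Let $u_i(x)$ be the time at which it reaches $x$, and put
\begin{equation}\label{e-dist}
\rho_i=2m_i\,e^{u_i/2},\qquad d_{ij}=\inf_M\,(\rho_i+\rho_j).
\end{equation}
Until the flow meets another horizon, $\rho_i$ is the area radius of its level sets. For flows issuing from two points of $\R^3$, $d_{ij}$ is the Euclidean distance between the points. We write
\[
\mu=\sum_i m_i,\qquad d=\min_{i\ne j}d_{ij}.
\]

\begin{thm}\label{t-sharp}
Let $(M^3,g)$ be an exterior region with $R\ge0$ and $N\ge2$ boundary components. Then
\begin{equation}\label{e-sharp}
\m\ \ge\ \sum_i m_i-\sum_{i<j}\frac{m_im_j}{d_{ij}}-C_N\,\frac{\mu^2}{d}\Big(\frac{\mu}{d}\Big)^{1/17},
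\end{equation}
where $C_N$ depends only on $N$.
\end{thm}

No symmetry, conformal flatness or curvature bound other than $R\ge0$ is assumed. The coefficient $1$ of the binding energy cannot be lowered (Appendix \ref{s-BL}). The exponent $1/17$ is only what the proof gives, and we do not know whether the error can be reduced to $O(\mu^3/d^2)$. If the sharp coefficient is given up, the dependence on $N$ disappears.

\begin{thm}\label{t-uniform}
There is an absolute constant $C$ such that every exterior region with $R\ge0$ and at least two boundary components satisfies
\[
\m\ \ge\ \sum_i m_i-C\,\frac{\mu^2}{d}.
\]
\end{thm}

Theorem \ref{t-uniform} rests on a result for boundaries that need not be minimal, which also counts the matter. For a closed surface $S$ with area $4\pi r^2$ and mean curvature $H$, let
\[
W(S)=\frac1{16\pi}\int_SH^2,\qquad m_H(S)=\frac r2\big(1-W(S)\big).
\]
For $E\subset M$, let $P(E)$ be the perimeter of $E$ in the interior of $M$. For a finite measure $\omega$ on $M$, let
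\[
\omega^*(s)=\sup\big\{\omega(E):\ E\subset M\text{ bounded and relatively open},\ P(E)\le4\pi s^2\big\}.
\]

\begin{thm}\label{t-add}
Let $(M^3,g)$ be AF with $R\ge0$. Suppose that $\p M$ is empty, or is area outer-minimizing and consists of spheres $S_1,\dots,S_N$ with $m_H(S_i)\ge0$. If $\omega$ is a measure with
\begin{equation}\label{e-omega}
0\le d\omega\le\frac{R}{16\pi}\,dV+\sum_i\frac{m_H(S_i)}{|S_i|}\,dA|_{S_i},
\end{equation}
then, for an absolute constant $C$,
\begin{equation}\label{e-add}
\m\ \ge\ \omega(M)-C\int_0^\infty\frac{\omega^*(s)^2}{s^2}\,ds .
\end{equation}
\end{thm}

The integral has the form of the Newtonian binding energy of a spherical body. There is no assumption on the topology of $M$.

The monotone quantities in \cite{HI,AMMO,HMT} use the Gauss--Bonnet theorem on connected level sets. We use such monotonicity for one black hole at a time. It carries the mass $m_i$ out to a sphere of radius $r_i$, with $\mu\ll r_i\ll d$ in the case of Theorem \ref{t-sharp}. We then fill each sphere by a conformally flat ball. The positive mass theorem bounds $\m$ from below by a Robin energy, in which the $i$-th sphere acts as a shell of mass at least $m_i+m_i^2/2r_i$. Finally we estimate the potential energy of the shells. The self-energy of each shell cancels the term $m_i^2/2r_i$, and the mutual energies give the binding term.

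Several ideas come from earlier work. Lower bounds for the mass by a Robin-type energy go back to Herzlich \cite{Herzlich}, and bounds of this kind involving the Willmore energy of a connected boundary appear in Miao \cite{Miao22} and in \cite{HMT}. Section \ref{s-iso} uses the harmonic function inequality of Bray, Kazaras, Khuri and Stern \cite{BKKS} in the manner of Dong and Song \cite{DS}. The test functions and the volume estimate along the flow follow Bray and Miao \cite{BM} and Shi \cite{Shi}. The dyadic truncation in Section \ref{s-add} is in the style of Maz'ya's capacitary inequalities.

Section \ref{s-robin} contains the Robin bound and Section \ref{s-iso} the isoperimetric estimates. Theorem \ref{t-add} is proved in Section \ref{s-add}. Section \ref{s-flow} concerns the flows, and Theorems \ref{t-sharp} and \ref{t-uniform} are proved in Section \ref{s-proof}. Section \ref{s-app} gives applications. Unless stated otherwise, $C$ denotes an absolute constant that may change from line to line.

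\section{A variational lower bound for the mass}\label{s-robin}

We use the sharp trace inequality on the unit ball $\mathbb B\subset\R^3$, due to Escobar \cite{Escobar} and Beckner \cite{Beckner}:
\begin{equation}\label{e-Escobar}
8\int_{\mathbb B}|\nabla f|^2+4\int_{\p\mathbb B}f^2\ \ge\ 8\sqrt\pi\,\Big(\int_{\p\mathbb B}f^4\Big)^{1/2}.
\end{equation}

\begin{prop}\label{p-robin}
Let $(M^3,g)$ be AF with $R\ge0$. Suppose that $\p M$ is empty or consists of smooth spheres $S_i$, with area radii $r_i$ and $W_i=W(S_i)\le1$. Let $\widehat M$ be obtained by attaching a ball to each $S_i$. Then there are a smooth function $w>0$ on $M$ tending to $1$ at infinity, a continuous metric $\wt g$ on $\widehat M$ equal to $w^4g$ on $M$, and a number $\wt\m\ge0$ such that
\begin{equation}\label{e-robin}
\m\ \ge\ \wt\m+\frac1{2\pi}\int_M|\nabla w|^2+\frac1{16\pi}\int_MRw^2+\sum_ir_i\big(1-\sqrt{W_i}\big)\fint_{S_i}w^2 .
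\end{equation}
Moreover, $\wt g$ is a uniform limit of smooth AF metrics with nonnegative scalar curvature whose masses tend to $\wt\m$.
\end{prop}

\begin{proof}
By uniformization, identify $S_i$ with $\p\mathbb B$ so that the induced metric is $h_i^4$ times the round metric, with $h_i>0$. Attach a copy $\mathbb B_i$ of $\mathbb B$ by this identification. Consider collections $(w,f_1,\dots,f_N)$ with $w-1\in L^6(M)$, $\nabla w\in L^2(M)$, $f_i\in H^1(\mathbb B_i)$, and $f_i=h_iw$ on $S_i$. Set
\[
Q=\int_M\big(8|\nabla w|^2+Rw^2\big)+\sum_i\Big[8\int_{\mathbb B_i}|\nabla f_i|^2+4\int_{\p\mathbb B_i}f_i^2-2\int_{S_i}Hw^2\Big].
\]
Here integrals over $\mathbb B_i$ and $\p\mathbb B_i$ are Euclidean, and $H$ is taken with respect to the normal $\nu$ pointing into $M$.

We have $\int_{\p\mathbb B_i}f_i^4=\int_{S_i}w^4$. By \eqref{e-Escobar} and two applications of the Cauchy--Schwarz inequality, the $i$-th bracket is at least
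\begin{equation}\label{e-bracket}
8\sqrt\pi\,\big(1-\sqrt{W_i}\big)\Big(\int_{S_i}w^4\Big)^{1/2}\ \ge\ 16\pi r_i\big(1-\sqrt{W_i}\big)\fint_{S_i}w^2\ \ge\ 0 .
\end{equation}
A bound on $Q$ therefore bounds $\nabla w$ in $L^2$, hence the traces of $w$, and hence each $f_i$ in $H^1$. The trace map into $L^2$ is compact, so $Q$ has a minimizer. Taking absolute values, we may assume it is nonnegative. It satisfies $-8\Delta w+Rw=0$, $\Delta f_i=0$, and
\begin{equation}\label{e-trans}
h_i^{-3}\big(2f_i+4\p_rf_i\big)=Hw+4\p_\nu w\quad\text{on }S_i .
\end{equation}
By regularity for transmission problems, $w$ and $f_i$ are smooth up to $S_i$. They are positive by the strong maximum principle, the Hopf lemma and \eqref{e-trans}. Standard weighted estimates give $w-1\in C^{2,\alpha}_{-\sigma'}$ for some $\sigma'>\frac12$.

Let $\wt g=w^4g$ on $M$ and $\wt g=f_i^4\delta$ on $\mathbb B_i$. This metric is scalar flat on each piece. The induced metrics on $S_i$ agree, and by \eqref{e-trans} so do the mean curvatures. Integration by parts shows that its mass is
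\[
\wt\m=\m-\frac1{2\pi}\lim_{r\to\infty}\int_{|x|=r}\p_\nu w=\m-\frac{Q}{16\pi}.
\]
Together with \eqref{e-bracket}, this gives \eqref{e-robin}. The approximating metrics, and with them the inequality $\wt\m\ge0$, are provided by Miao's smoothing of corners \cite{Miao02}.
\end{proof}

\begin{rem}\label{r-rough}
We will meet spheres that are only $C^{1,\alpha}$, with bounded weak mean curvature and $W_i<1$. They are locally $W^{2,2}$ graphs, so they can be approximated in $C^1\cap W^{2,2}$ by smooth spheres. The Willmore energies converge, and the regions outside the spheres are related by diffeomorphisms tending to the identity in $C^1$. Hence, if $D$ is the region outside the original spheres,
\[
\m\ \ge\ \inf_w\Big\{\frac1{2\pi}\int_D|\nabla w|^2+\sum_ir_i\big(1-\sqrt{W_i}\big)\fint_{S_i}w^2\Big\},
\]
where $w$ ranges over locally Lipschitz functions tending to $1$ at infinity. Truncation shows that we may require $0\le w\le1$.
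\end{rem}

\section{Isoperimetric inequalities away from a small set}\label{s-iso}

An AF manifold of small mass may contain long thin throats, so it satisfies no uniform isoperimetric inequality. In this section we cut the throats off.

We use the following result \cite[Theorem 1.1]{BKKS}. On an exterior region with $R\ge0$, let $y^1,y^2,y^3$ be the harmonic functions that are asymptotic to the coordinate functions and satisfy the Neumann condition on the boundary. Then
\begin{equation}\label{e-BKKS}
\int\frac{|\nabla^2y^k|^2}{|\nabla y^k|}\le16\pi\m,\qquad k=1,2,3 .
\end{equation}

\begin{lma}\label{l-q}
Let $X$ be an AF $3$-manifold with $R\ge0$ and mass $\m$, which is an exterior region or has no boundary. There is a locally Lipschitz function $q:X\to[0,\frac12]$, tending to $0$ at infinity and equal to $\frac12$ near $\p X$, such that $\int_X|\nabla q|^2\le C\m$ and the following holds. If $0<\e\le\frac12$ and $f\ge0$ is a $BV$ function with compact support in $\{q<\e\}$, then
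\begin{equation}\label{e-iso}
(36\pi)^{1/3}\|f\|_{L^{3/2}}\le(1+C\e)\int|\nabla f| .
\end{equation}
\end{lma}

\begin{proof}
On the exterior region of $X$ \cite[Lemma 4.1]{HI}, let $q_0$ be the Hilbert--Schmidt norm of the matrix $\la\nabla y^j,\nabla y^k\ra-\delta^{jk}$. It tends to $0$ at infinity. On the boundary of this region the three gradients are tangential, so $q_0\ge1$ there. Put $q=\min(q_0,\frac12)$, and extend $q$ by $\frac12$ to the rest of $X$. Where $q<\frac12$ we have $|\nabla y^k|\le2$ and $|\nabla q|\le C\sum_k|\nabla^2y^k|$. The energy bound now follows from \eqref{e-BKKS}.

On $\{q<\e\}$ the map $Y=(y^1,y^2,y^3)$ is a local diffeomorphism to $\R^3$ that distorts lengths by a factor at most $1+C\e$. Define $\bar f(z)=\sum_{Y(x)=z}f(x)$. For smooth $f$, a partition of unity and a change of variables give
\[
\int_{\R^3}|\nabla\bar f|\le(1+C\e)\int|\nabla f|,\qquad\int f^{3/2}\le(1+C\e)\int_{\R^3}\bar f^{\,3/2}.
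\]
The second inequality uses $\sum a_k^{3/2}\le(\sum a_k)^{3/2}$. The Euclidean isoperimetric inequality for $\bar f$ gives \eqref{e-iso}, and the $BV$ case follows by approximation.
\end{proof}

The next lemma converts a bound on energy into a bound on area.

\begin{lma}\label{l-area}
Let $D$ be a complete Riemannian $3$-manifold, possibly with boundary. Let $F:D\to[0,1]$ be locally Lipschitz and tend to $0$ at infinity. Suppose that $\|f\|_{L^{3/2}}\le\Lambda\int|\nabla f|$ for all Lipschitz $f\ge0$ with compact support in $\{F<1\}$, where the support may meet $\p D$. Then $\zeta=\min\big(1,(3F-1)_+\big)$ satisfies
\[
\int_D|\nabla\zeta|\le C\Lambda^3\Big(\int_D|\nabla F|^2\Big)^2 .
\]
\end{lma}

\begin{proof}
Applying the hypothesis to $f^4$ gives $\|f\|_{L^6}\le4\Lambda\|\nabla f\|_{L^2}$. Take $f=\psi(F)$, where $\psi\ge0$ is a fixed function supported in $[\frac16,\frac56]$ and equal to $1$ on $[\frac13,\frac23]$. It follows that $\{\frac13\le F\le\frac23\}$ has volume at most $C\Lambda^6(\int|\nabla F|^2)^3$. Since $\nabla\zeta$ vanishes off this set, the Cauchy--Schwarz inequality finishes the proof.
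\end{proof}

Taking $F=\min(q/\e,1)$ and $\chi=1-\zeta$, we obtain:

\begin{cor}\label{c-chi}
In the setting of Lemma \ref{l-q}, for each $\e\in(0,\frac12]$ there is a Lipschitz function $\chi:X\to[0,1]$, equal to $1$ near infinity and supported in $\{q<\e\}$, with $\int|\nabla\chi|\le C\e^{-4}\m^2$.
\end{cor}

\section{Additivity of Hawking masses}\label{s-add}

If $\p M$ is outer-minimizing, then $|E\cap\p M|\le P(E)$ for all bounded relatively open sets $E$. By the co-area formula, $\int_{\p M}f\le\int_M|\nabla f|$ for compactly supported Lipschitz $f\ge0$. Theorem \ref{t-add} is therefore a special case of the following statement.

\begin{prop}\label{p-add}
Theorem \ref{t-add} remains true if the outer-minimizing condition is replaced by
\begin{equation}\label{e-trace4}
\int_{\p M}f\le4\int_M|\nabla f|\quad\text{for all compactly supported Lipschitz }f\ge0 .
\end{equation}
\end{prop}

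\begin{proof}
Take $w$, $\wt g$ and $\wt\m$ from Proposition \ref{p-robin}, and set $v=\min(|1-w|,\frac12)$. We have $w^2\ge1-4v$ and $r_i(1-\sqrt{W_i})\ge m_H(S_i)$. Hence \eqref{e-robin} and \eqref{e-omega} give
\begin{equation}\label{e-add1}
\m\ge\omega(M)+\wt\m+\frac1{2\pi}\int_M|\nabla v|^2-4\int_Mv\,d\omega .
\end{equation}
Fix $\eta>0$. Choose a smooth AF metric $g'$ on $\widehat M$ with nonnegative scalar curvature, with $\frac12\wt g\le g'\le2\wt g$, and with mass at most $\wt\m+\eta$. Let $q$ be the function of Lemma \ref{l-q} for $g'$. For $k\ge1$ put
\[
t_k=2^{-k},\qquad s_k=\wt\m+\eta+t_k^{-2}\int_{\{t_k/2<v<t_k\}}|\nabla v|^2,
\]
and define on $M$
\[
F_k=\max\Big(2q,\ \min\big(1,(2v/t_k-1)_+\big)\Big).
\]

On $\{F_k<1\}$ we have $q<\frac12$ and $|w-1|<\frac12$. The metrics $g$ and $g'$ are thus comparable on this set, with absolute constants. Since $\nabla F_k=0$ almost everywhere on $\{F_k=1\}$, we get $\int_M|\nabla F_k|^2\le Cs_k$. If $f\ge0$ is Lipschitz with compact support in $\{F_k<1\}$, extend it by zero to $\widehat M$. Then \eqref{e-iso} and \eqref{e-trace4} give
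\[
\|f\|_{L^{3/2}}\le C\Big(\int_M|\nabla f|+\int_{\p M}f\Big)\le C\int_M|\nabla f| .
\]
By Lemma \ref{l-area} and the co-area formula, some superlevel set of $F_k$ contains $\{v\ge t_k\}$ and has perimeter at most $Cs_k^2$. Thus $\omega(\{v\ge t_k\})\le\omega^*(C_0s_k)$ for an absolute constant $C_0$.

Now $v\le\sum_kt_k\mathbf 1_{\{v\ge t_k\}}$ and $\sum_kt_k^2<1$. So \eqref{e-add1} implies
\[
\m+\eta\ \ge\ \omega(M)+\sum_{k\ge1}\Big(\frac1{2\pi}t_k^2s_k-4t_k\,\omega^*(C_0s_k)\Big).
\]
The $k$-th term is negative only if $t_k<8\pi\,\omega^*(C_0s_k)/s_k$. Fix $j\in\mathbb Z$ and consider the negative terms with $2^j\le s_k<2^{j+1}$. The corresponding numbers $t_k$ are distinct powers of $2$, so their sum is at most $16\pi\,2^{-j}\omega^*(C_02^{j+1})$. These terms therefore contribute at least
\[
-64\pi\,2^{-j}\,\omega^*(C_02^{j+1})^2\ \ge\ -256\pi C_0\int_{C_02^{j+1}}^{C_02^{j+2}}\frac{\omega^*(s)^2}{s^2}\,ds .
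\]
Sum over $j$ and let $\eta\to0$.
\end{proof}

\section{The flows issuing from the horizons}\label{s-flow}

Let $M$ be an exterior region with $R\ge0$. Fill each $\Sigma_i$ by an open ball $B_i$, and extend $g$ to a smooth metric on the resulting manifold $\overline M\cong\R^3$. None of our constants depends on this extension. Since $\p M$ is strictly outer-minimizing in $M$, each $B_i$ is a strictly minimizing hull in $\overline M$. We use the following results of \cite[Sections 1--6]{HI}.

\smallskip
(a) There is a proper weak solution $\hat u_i$ of inverse mean curvature flow in $\overline M$ with initial region $B_i$. It is locally Lipschitz, and it minimizes
\[
u\mapsto\int\big(|\nabla u|+u|\nabla\hat u_i|\big)
\]
under compactly supported variations outside $\overline{B_i}$. Put $\hat\rho_i=2m_ie^{\hat u_i/2}$ outside $B_i$, and for $s\ge2m_i$ let
\[
\Omega_i(s)=B_i\cup\{\hat\rho_i<s\},\qquad S_i(s)=\p\Omega_i(s).
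\]
Each $\Omega_i(s)$ is a minimizing hull. The surface $S_i(s)$ is $C^{1,\alpha}$, has area $4\pi s^2$, and has bounded weak mean curvature. For almost every $s$, this mean curvature equals $|\nabla\hat u_i|>0$ almost everywhere. In $C^1$, the surfaces depend on $s$ continuously from the left, and they converge to $\Sigma_i$ as $s\downarrow2m_i$.

\smallskip
(b) When the flow is about to enter another ball, its region is replaced by a minimizing hull that absorbs at least one further ball, and the flow is restarted. A replacement increases the area by an amount between $0$ and the total area of the absorbed horizons. The arrival time of this modified flow is the locally Lipschitz function $u_i$ in \eqref{e-dist}. Its surfaces are connected and their Hawking mass is nondecreasing. In particular they have $m_H\ge m_i$ and $W<1$. Before the first replacement,
\begin{equation}\label{e-genus}
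m_H(S_i(s_2))-m_H(S_i(s_1))\ge\frac12\int_{s_1}^{s_2}\operatorname{genus}\big(S_i(s)\big)\,ds .
\end{equation}

\smallskip
For the rest of this section assume $4\mu\le d$. On $\Sigma_j$ we have $\rho_i\ge d-2m_j\ge d/2$ for $i\neq j$. So no replacement occurs before $\rho_i$ reaches $d/2$, and
\begin{equation}\label{e-agree}
\min(\hat\rho_i,d/2)=\min(\rho_i,d/2)\quad\text{on }M.
\end{equation}
In particular, at any point at most one of the functions $\hat\rho_i$ is less than $d/2$.

\begin{lma}\label{l-trace}
Let $r_i\ge2m_i$ satisfy $\sum_ir_i^2\le d^2/8$. Put $S_i=S_i(r_i)$ and $D=\overline M\setminus\bigcup_i\Omega_i(r_i)$. If $f\ge0$ is locally Lipschitz on $D$ and tends to $0$ at infinity, then
\begin{equation}\label{e-T0}
\frac1{r_i^2}\int_{S_i}f\le\int_D\frac{|\nabla f|}{\hat\rho_i^2}+\frac4{d^2}\sum_{j\ne i}\int_{S_j}f
\end{equation}
for each $i$, and
\begin{equation}\label{e-T1}
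\int_{\p D}f\le3\int_D|\nabla f| .
\end{equation}
\end{lma}

\begin{proof}
Replacing $f$ by $(f-\eta)_+$ and letting $\eta\to0$, we may assume that $f$ has compact support. Write $u=\hat u_i$. Compare $u$ with $u-\tau\varphi$ in (a) and let $\tau\downarrow0$. This gives
\[
\int\varphi|\nabla u|\le-\int_{\{\nabla u\ne0\}}\Big\la\frac{\nabla u}{|\nabla u|},\nabla\varphi\Big\ra+\int_{\{\nabla u=0\}}|\nabla\varphi| .
\]
Suppose first that $f$ is defined on all of $\overline M$. Take $\varphi=fe^{-u}\psi(u)$, where $\psi\ge0$ is nondecreasing and vanishes near $0$. Then
\[
\int fe^{-u}\psi'(u)|\nabla u|\le\int e^{-u}\psi(u)|\nabla f| .
\]
Let $\psi$ tend to a step function. The co-area formula and the continuity properties in (a) give
\[
\frac1{r_i^2}\int_{S_i}f\le\int_{\overline M\setminus\Omega_i(r_i)}\frac{|\nabla f|}{\hat\rho_i^2}.
\]
If $f$ is given only on $D$, extend it and cut it off in ever thinner collars inside the surfaces $S_j$, $j\ne i$. Since $\hat\rho_i\ge d/2$ on $S_j$, we obtain \eqref{e-T0}.

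On $D$ we have $\sum_ir_i^2\hat\rho_i^{-2}\le1+4d^{-2}\sum_ir_i^2\le\frac32$. Multiplying \eqref{e-T0} by $r_i^2$ and summing gives $\int_{\p D}f\le\frac32\int_D|\nabla f|+\frac12\int_{\p D}f$, which is \eqref{e-T1}.
\end{proof}

Let $\chi$ be the function of Corollary \ref{c-chi} for $M$ and a parameter $\e$. Extend it by zero to the balls, and set
\[
V_i(s)=\int_{\Omega_i(s)}\chi^{3/2},\qquad\beta_i(s)=\int_{\Omega_i(s)}|\nabla\chi|+\int_{S_i(s)}(1-\chi).
\]
Applying \eqref{e-iso} to $\chi\mathbf 1_{\Omega_i(s)}$ gives
\begin{equation}\label{e-Vup}
(36\pi)^{1/3}V_i(s)^{2/3}\le(1+C\e)\Big(4\pi s^2+\int_{\Omega_i(s)}|\nabla\chi|\Big).
\end{equation}

\begin{lma}\label{l-sphere}
There is an absolute constant $\delta_0\in(0,\frac18]$ with the following property. Suppose $\ell\le d/8$, $\delta\le\delta_0$, and
\[
\e\le\delta,\qquad m_i\le\delta\ell,\qquad\beta_i(2\ell)\le\delta\ell^2 .
\]
Then there is $r_i\in(\ell/2,\ell)$ such that $S_i(r_i)$ is a sphere and $V_i(r_i)\ge(1-C\delta)\frac43\pi r_i^3$.
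\end{lma}

\begin{proof}
For $s<2\ell$, the minimizing hull property of $\Omega_i(s)$, applied to the superlevel sets of $(1-\chi)\mathbf 1_{\Omega_i(2\ell)}$, gives $\int_{S_i(s)}(1-\chi)\le\beta_i(2\ell)$. By H\"older's inequality,
\[
\int_{S_i(s)}\frac{\chi^{3/2}}H\ge\frac{(4\pi s^2-\delta\ell^2)_+^{3/2}}{\sqrt{16\pi W(s)}},\qquad W(s):=W(S_i(s))<1 .
\]
Now use the co-area formula, the relation $d\hat u_i=2\,ds/s$, and the inequality $(a-b)_+^{3/2}\ge a^{1/2}(a-\frac32b)_+$. For $r\le2\ell$ we find
\begin{equation}\label{e-Vlow}
V_i(r)\ge\int_{2m_i}^r\big(4\pi s^2-\tfrac32\delta\ell^2\big)_+\,W(s)^{-1/2}\,ds .
\end{equation}
This gives the asserted volume bound for every $r_i\in(\ell/2,\ell)$.

Suppose that no $S_i(s)$ with $s\in(\ell/2,\ell)$ is a sphere. By \eqref{e-genus}, $m_H(S_i(s))\ge\ell/4$ on $[\ell,2\ell]$, and so $W(s)\le\frac34$ there. Then \eqref{e-Vlow} gives
\[
V_i(2\ell)\ge\tfrac43\pi\ell^3\big(1+\tfrac{14}{\sqrt3}-C\delta\big),
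\]
whereas \eqref{e-Vup} gives $V_i(2\ell)\le\frac43\pi\ell^3(8+C\delta)$. These are incompatible when $\delta_0$ is small.
\end{proof}

\section{The inequalities for black holes}\label{s-proof}

Both theorems are clear if $\m\ge\mu$. Since $\m\ge0$, they are also clear, with a large constant, if $\mu/d$ is bounded away from zero. So we assume that $\m<\mu$ and that $\mu/d$ is small. The smallness threshold is absolute in the first proof and depends on $N$ in the second.

\begin{proof}[Proof of Theorem \ref{t-uniform}]
Take $\e=\delta=\delta_0$ and $\ell_i=\frac d8\sqrt{m_i/\mu}$. Then $m_i/\ell_i\le8\mu/d\le\delta_0$ and $\sum_i(2\ell_i)^2=d^2/16$. Apply \eqref{e-T1} to $1-\chi$ with radii $2\ell_i$, and use Corollary \ref{c-chi}:
\[
\sum_i\beta_i(2\ell_i)\le4\int|\nabla\chi|\le C\mu^2 .
\]
Let $I$ be the set of indices with $\beta_i(2\ell_i)\le\delta_0\ell_i^2$. The remaining black holes have little mass:
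\begin{equation}\label{e-bad}
\sum_{i\notin I}m_i=\frac{64\mu}{d^2}\sum_{i\notin I}\ell_i^2\le C\frac{\mu^3}{d^2}.
\end{equation}

For $i\in I$, Lemma \ref{l-sphere} gives a sphere $S_i=S_i(r_i)$ with $r_i\in(\ell_i/2,\ell_i)$. For $i\notin I$, let $S_i=\Sigma_i$. In both cases $m_H(S_i)\ge m_i$. On the region $D$ outside these spheres, let $\omega$ be the sum over $i\in I$ of the uniform measures of mass $m_i$ on $S_i$. Its density is at most $C\mu/d^2$, so \eqref{e-T1} gives
\[
\omega^*(s)\le\min\big(\mu,\ C\mu s^2/d^2\big),\qquad\int_0^\infty\frac{\omega^*(s)^2}{s^2}\,ds\le C\frac{\mu^2}d .
\]
Approximate the spheres by smooth ones as in Remark \ref{r-rough}. The masses and the constant $3$ in \eqref{e-T1} change arbitrarily little, so Proposition \ref{p-add} applies. In the limit, $\m\ge\sum_{i\in I}m_i-C\mu^2/d$. Together with \eqref{e-bad}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sharp}]
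In this proof $C$ may depend on $N$. Set
\[
\theta=(\mu/d)^{2/17},\qquad\ell=\theta d,\qquad\lambda=\mu/\ell=\theta^{15/2},\qquad\e=\theta^3 .
\]
By Corollary \ref{c-chi}, $\int|\nabla\chi|\le C\e^{-4}\mu^2=C\theta^3\ell^2$. Since the regions $\Omega_i(s)$ are minimizing hulls,
\begin{equation}\label{e-chiS}
\int_{S_i(s)}(1-\chi)\le\int|\nabla\chi|\le C\theta^3\ell^2 .
\end{equation}
So Lemma \ref{l-sphere} applies with $\delta=C\theta^3$. Let $S_i=S_i(r_i)$, with $r_i\in(\ell/2,\ell)$, be the resulting spheres, and let $D$ be the region outside them. Lemma \ref{l-trace} applies because $\theta$ is small.

Let $\mathcal H$ be the space of locally Lipschitz functions on $D$ that have finite energy and tend to $0$ at infinity. On $\mathcal H$ put
\[
\la f,h\ra=\frac1{4\pi}\int_D\nabla f\cdot\nabla h,\qquad\|f\|^2=\la f,f\ra,\qquad L_i(f)=\fint_{S_i}f .
\]

\smallskip
\emph{Step 1: a trace inequality with sharp leading constant.} We claim that for $f\in\mathcal H$,
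\begin{equation}\label{e-T}
L_i(f)\le(1+C\theta^3)\frac{\|f\|}{\sqrt{r_i}}+C\theta^3\sup_D|f|+C\theta^2\max_{j\ne i}\sup_{S_j}|f| .
\end{equation}
By \eqref{e-Vup}, $V_i(s)\le(1+C\theta^3)\frac43\pi s^3$ for all $s\ge r_i$. By Lemma \ref{l-sphere}, $V_i(r_i)\ge(1-C\theta^3)\frac43\pi r_i^3$. Since $\chi^2\le\chi^{3/2}$,
\[
\int_D\frac{\chi^2}{\hat\rho_i^4}\le\int_{r_i}^\infty\frac{4}{s^{5}}\big(V_i(s)-V_i(r_i)\big)\,ds\le(1+C\theta^3)\frac{4\pi}{r_i}.
\]
Apply \eqref{e-T0} to $\chi|f|$. The term $\int_D\chi|\nabla f|\hat\rho_i^{-2}$ is estimated by the Cauchy--Schwarz inequality and the last display. The term containing $\nabla\chi$, and the error made in replacing $\chi|f|$ by $|f|$ on $S_i$, are controlled by \eqref{e-chiS}. This proves \eqref{e-T}.

\smallskip
\emph{Step 2: the function $\phi_i=1/\rho_i$ almost represents $L_i$.} We have $\phi_i=1/r_i$ on $S_i$ and $0<\phi_i\le1/r_i$ on $D$. By the definition of $d_{ij}$,
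\begin{equation}\label{e-phiSj}
\phi_i\le\frac1{d_{ij}-\ell}\quad\text{on }S_j,\ j\ne i .
\end{equation}
Replacements occur only where $\rho_i\ge d/2$. By (b), the surface of the modified flow on which $\rho_i=s$ therefore has area at most $4\pi s^2(1+C\mu^2/d^2)$. It also has $W<1$, so the integral of its mean curvature is at most $8\pi s(1+C\theta^3)$. Since $|\nabla\phi_i|=|\nabla u_i|/2\rho_i$, the co-area formula gives
\begin{equation}\label{e-C}
\|\phi_i\|^2\le\frac1{4\pi}\int_{r_i}^\infty\frac{8\pi s(1+C\theta^3)}{4s^2}\,\frac{2\,ds}s=\frac{1+C\theta^3}{r_i}.
\end{equation}

Thus $\phi_i$ almost attains equality in \eqref{e-T}. Let $h\in\mathcal H$ and $t\in\R$. Apply \eqref{e-T} to $f=r_i\phi_i+th$, and bound the first term on the right by $\frac12(1+C\theta^3)^2+\|f\|^2/2r_i$. By \eqref{e-phiSj}, $r_i\phi_i\le2\theta$ on $S_j$ for $j\ne i$. Using \eqref{e-C}, we find
\[
t\big(L_i(h)-\la\phi_i,h\ra\big)\le C\theta^3+\frac{t^2\|h\|^2}{\ell}+C\theta^2|t|\sup_D|h| .
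\]
For $h\neq0$ choose $t=\pm\theta^{3/2}\sqrt\ell/\|h\|$. This gives
\begin{equation}\label{e-riesz}
\big|L_i(h)-\la\phi_i,h\ra\big|\le C\theta^{3/2}\frac{\|h\|}{\sqrt\ell}+C\theta^2\sup_D|h| .
\end{equation}
In particular, taking $h=\phi_j$ with $j\ne i$,
\begin{equation}\label{e-cross}
\la\phi_i,\phi_j\ra\le\frac1{d_{ij}-\ell}+C\frac{\theta^{3/2}}\ell\le\frac1{d_{ij}}+C\frac{\theta^{1/2}}d .
\end{equation}

\smallskip
\emph{Step 3: the Robin energy.} Since $m_H(S_i)\ge m_i$,
\[
r_i\big(1-\sqrt{W(S_i)}\big)\ge r_i\big(1-\sqrt{1-2m_i/r_i}\big)\ge m_i+\frac{m_i^2}{2r_i}=:e_i .
\]
Note that $m_i\le e_i\le(1+\lambda)m_i$. Fix $\eta\in(0,\mu-\m)$. By Remark \ref{r-rough} and the inequality $(1-v)^2\ge1-2v$, there is $v\in\mathcal H$ with $0\le v\le1$ and
\begin{equation}\label{e-energy}
\m+\eta\ \ge\ \sum_ie_i+2\|v\|^2-2\sum_ie_iL_i(v).
\end{equation}
Since $\m+\eta<\sum_ie_i$, it follows that
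\begin{equation}\label{e-apriori0}
\|v\|^2<\sum_ie_iL_i(v)\le2\mu\max_iL_i(v).
\end{equation}

Before using \eqref{e-riesz} we must remove the large values of $v$. For $t>0$ let $F=\max\big(2q,\min(v/t,1)\big)$ on $D$, where $q$ is given by Lemma \ref{l-q} for $M$. By \eqref{e-iso} and \eqref{e-T1}, the hypothesis of Lemma \ref{l-area} holds with an absolute constant $\Lambda$. That lemma and \eqref{e-T1} give
\[
|S_i\cap\{v\ge t\}|\le\int_{S_i}\zeta\le C\Big(\mu+\frac{\|v\|^2}{t^2}\Big)^2 .
\]
Integrating in $t$ and using $v\le1$, we obtain for every $\tau>0$
\begin{equation}\label{e-tail}
L_i\big((v-\tau)_+\big)\le C\lambda^2+C\frac{\|v\|^4}{\ell^2\tau^3}.
\end{equation}
The choice $\tau=\|v\|/\sqrt\ell$ gives $L_i(v)\le C\|v\|/\sqrt\ell+C\lambda^2$. Together with \eqref{e-apriori0}, this yields
\[
\|v\|\le C\lambda\sqrt\ell .
\]
Now take $\tau=\lambda\theta^{-1/2}$ and $h=\min(v,\tau)$. Then $\|h\|\le\|v\|$, and \eqref{e-tail} and \eqref{e-riesz} give
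\begin{equation}\label{e-Lv}
L_i(v)\le L_i(h)+C\lambda\theta^{3/2}\le\la\phi_i,h\ra+C\lambda\theta^{3/2}.
\end{equation}

\smallskip
\emph{Step 4: cancellation of the self-energy.} Put $\Phi=\sum_ie_i\phi_i$, and note that $\mu\lambda\theta^{3/2}=\theta^{1/2}\mu^2/d$. By \eqref{e-energy} and \eqref{e-Lv},
\begin{align*}
\m+\eta&\ge\sum_ie_i+2\|h\|^2-2\la\Phi,h\ra-C\theta^{1/2}\frac{\mu^2}d\\
&\ge\sum_ie_i-\frac12\|\Phi\|^2-C\theta^{1/2}\frac{\mu^2}d .
\end{align*}
By \eqref{e-C}, \eqref{e-cross} and $e_i\le(1+\lambda)m_i$,
\[
\frac12\|\Phi\|^2\le\sum_i\frac{m_i^2}{2r_i}+\sum_{i<j}\frac{m_im_j}{d_{ij}}+C\theta^{1/2}\frac{\mu^2}d .
\]
The first sum on the right equals $\sum_i(e_i-m_i)$. Since $\theta^{1/2}=(\mu/d)^{1/17}$, letting $\eta\to0$ gives \eqref{e-sharp}.
\end{proof}

\section{Applications}\label{s-app}

The first application is a counterpart, for disconnected boundaries, of the inequality $m_H(\p M)\le\m$ of \cite{HI} and \cite{HMT}.

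\begin{cor}
Let $(M^3,g)$ be AF with $R\ge0$. Suppose $\p M$ is area outer-minimizing and consists of spheres with area radii $r_i$ and Hawking masses $h_i\ge0$. Then
\[
\m\ge\sum_ih_i-C\sum_{i,j}\frac{h_ih_j}{\max(r_i,r_j)} .
\]
\end{cor}

\begin{proof}
Let $\omega$ be the boundary part of the measure in \eqref{e-omega}. Since $|E\cap\p M|\le P(E)$, we have $\omega^*(s)\le\sum_ih_i\min(1,s^2/r_i^2)$. Expand the square in \eqref{e-add} and use $\int_0^\infty\min(1,s^2/r^2)\,s^{-2}\,ds=2/r$.
\end{proof}

Next, the ADM mass controls the total scalar curvature unless the curvature concentrates on the scale of its own Schwarzschild radius.

\begin{cor}
Let $(M^3,g)$ be AF without boundary, with $R\ge0$. Suppose that
\[
\frac1{16\pi}\int_ER\le\delta\sqrt{\frac{|\p E|}{4\pi}}
\]
for every bounded open set $E$ of finite perimeter. Then
\[
\m\ge\frac{1-C\delta}{16\pi}\int_MR .
\]
\end{cor}

\begin{proof}
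For $d\omega=R\,dV/16\pi$ we have $\omega^*(s)\le\min(\delta s,\omega(M))$. The integral in \eqref{e-add} is then at most $2\delta\,\omega(M)$.
\end{proof}

Finally, Theorem \ref{t-uniform} restricts the configurations for which \eqref{e-Bray} is close to an equality.

\begin{cor}
Let $M$ be an exterior region with $R\ge0$ and $N\ge2$. If $\m<\sum_im_i$, then two of the black holes satisfy
\[
d_{ij}\le\frac{C\mu^2}{\mu-\m}.
\]
In particular, two black holes of equal mass $m_1$ with $\m\le\frac32m_1$ lie within distance $d_{12}\le Cm_1$ of each other.
\end{cor}

\appendix
\section{Brill--Lindquist data and sharpness}\label{s-BL}

Let $|x_1-x_2|=1$ and $s_i=|x-x_i|$, and consider
\[
g=U^4\delta,\qquad U=1+\frac a{s_1}+\frac a{s_2},\qquad\m=4a .
\]
For small $a$ the exterior region is bounded by two spheres. After dilation by $1/a$ about $x_i$, the sphere $\Sigma_i$ converges to the unit sphere; see \cite{BL,CM}. In particular $m_i=2a(1+o(1))$ as $a\to0$.

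\begin{prop}
As $a\to0$, we have $\mu/d\to0$ and
\[
m_1+m_2-\m\ge(1-o(1))\,\frac{m_1m_2}{d_{12}} .
\]
Hence the coefficient of the binding energy in Theorem \ref{t-sharp} and the order of the correction in Theorem \ref{t-uniform} are optimal.
\end{prop}

\begin{proof}
On $\Sigma_1$ we have $U\ge c+a/s_1$, with $c=1+a-O(a^2)$. The metric $(c+a/s_1)^4\delta$ is Schwarzschild of mass $2ac$, and its horizon minimizes area among surfaces enclosing $x_1$. So $m_1\ge2ac$, and likewise $m_2\ge2ac$. Therefore
\[
m_1+m_2-\m\ge4a^2-O(a^3)=(1-o(1))\,m_1m_2 .
\]
It remains to show that $\liminf d_{12}\ge1$.

Fix a small $\eta>0$ and write $s=s_1$. For small $a$, the coordinate spheres with $(1+\eta)a\le s\le1-\eta$ satisfy
\[
U^2H=\frac2s+\frac{4\p_sU}U\ge b'(s)>0,\qquad b(s)=2\log\Big(s\big(1+\tfrac as\big)^2\Big)-\frac{4as}{\eta^2}.
\]
Thus $b$ is a smooth subsolution of inverse mean curvature flow on this annulus.

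We claim that the region $K$ bounded by $\{s=1-2\eta\}$ is a strictly minimizing hull in $\overline M$ when $a$ is small. Otherwise the boundary of its hull contains a minimal piece. By strict mean convexity of the coordinate spheres, this piece crosses $\{s=1-\frac32\eta\}$. By the monotonicity formula it then has area at least $c_1\eta^2$ in $\{s\ge1-\frac74\eta\}$, where $c_1>0$ is absolute. Radial projection onto $\p K$ does not increase Euclidean area, and it shrinks this part by a factor at most $1-c_2\eta$, with $c_2>0$ absolute. The projection of the part of the hull's boundary lying in $M$ covers $\p K$, apart from the shadow of $B_2$, which has area $O(a^2)$. Since $U\ge1$ everywhere and $U=1+O(a/\eta)$ on $\p K$, the hull has larger perimeter than $K$ for small $a$. This is a contradiction.

The flow from $\Sigma_1$ therefore cannot jump out of $K$, and the comparison principle \cite[Theorem 2.2]{HI} gives
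\[
u_1\ge b\big(\min(s,1-2\eta)\big)-b\big((1+\eta)a\big)\qquad\text{for }s\ge(1+\eta)a .
\]
As $2m_1=4a(1+o(1))$, it follows that $\rho_1\ge(1-C\eta)\min(s_1,1)$ on $M$ for small $a$. The same bound holds for $\rho_2$. Since $s_1+s_2\ge1$, we conclude that $d_{12}\ge1-C\eta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMMO} V. Agostiniani, C. Mantegazza, L. Mazzieri and F. Oronzio, \emph{Riemannian Penrose inequality via nonlinear potential theory}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2025).

\bibitem{Beckner} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem{BiZhu} Y. Bi and J. Zhu, \emph{Riemannian Penrose inequality in all dimensions}, arXiv:2605.00680.

\bibitem{Bray} H. L. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001), 177--267.

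\bibitem{BKKS} H. L. Bray, D. Kazaras, M. Khuri and D. Stern, \emph{Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds}, J. Geom. Anal. \textbf{32} (2022), Paper 184.

\bibitem{BrayLee} H. L. Bray and D. A. Lee, \emph{On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. \textbf{148} (2009), 81--106.

\bibitem{BM} H. L. Bray and P. Miao, \emph{On the capacity of surfaces in manifolds with nonnegative scalar curvature}, Invent. Math. \textbf{172} (2008), 459--475.

\bibitem{BL} D. R. Brill and R. W. Lindquist, \emph{Interaction energy in geometrostatics}, Phys. Rev. \textbf{131} (1963), 471--476.

\bibitem{CM} P. T. Chru\'sciel and R. Mazzeo, \emph{On `many-black-hole' vacuum spacetimes}, Classical Quantum Gravity \textbf{20} (2003), 729--754.

\bibitem{DWY} S. Dain, G. Weinstein and S. Yamada, \emph{A counterexample to a Penrose inequality conjectured by Gibbons}, Classical Quantum Gravity \textbf{28} (2011), 085015.

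\bibitem{DS} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. \textbf{239} (2025), 287--319.

\bibitem{Escobar} J. F. Escobar, \emph{Sharp constant in a Sobolev trace inequality}, Indiana Univ. Math. J. \textbf{37} (1988), 687--698.

\bibitem{Gibbons} G. W. Gibbons, \emph{The isoperimetric and Bogomolny inequalities for black holes}, in Global Riemannian Geometry, Ellis Horwood, 1984, 194--202.

\bibitem{Herzlich} M. Herzlich, \emph{A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds}, Comm. Math. Phys. \textbf{188} (1997), 121--133.

\bibitem{HMT} S. Hirsch, P. Miao and L.-F. Tam, \emph{Monotone quantities of $p$-harmonic functions and their applications}, Pure Appl. Math. Q. \textbf{20} (2024), 599--644.

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

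\bibitem{Mars} M. Mars, \emph{Present status of the Penrose inequality}, Classical Quantum Gravity \textbf{26} (2009), 193001.

\bibitem{Miao02} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002), 1163--1182.

\bibitem{Miao22} P. Miao, \emph{Mass, capacitary functions, and the mass-to-capacity ratio}, Peking Math. J. \textbf{8} (2025).

\bibitem{OAI} OpenAI, \emph{The spacetime Penrose inequality and enclosing area}, preprint, 2026, github.com/openai/math.

\bibitem{Shi} Y. Shi, \emph{The isoperimetric inequality on asymptotically flat manifolds with nonnegative scalar curvature}, Int. Math. Res. Not. (2016), no. 22, 7038--7050.

\end{thebibliography}

\end{document}
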